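\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mf}{\mathfrak}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Acan}{A_{\mathrm{can}}}
\newcommand{\Fcan}{F_{\mathrm{can}}}
\newcommand{\Astd}{A_{\mathrm{std}}}
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
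\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\Hom}{Hom}

\title{Uniqueness of Asymptotically Conical $G_2$-Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the G\"unaydin--Nicolai instanton is, up to translation, dilation and gauge, the only $G_2$-instanton on $\R^7$ with structure group $G_2$ that has the canonical connection of $S^6$ as a tangent cone at infinity. We also prove that it is unobstructed. This removes the unobstructedness hypothesis from a theorem of Driscoll, along with the need for a decay rate. The main tool is a monotonicity formula that combines a Bogomolny identity with Hardy's inequality. It allows larger structure groups, and it gives the same uniqueness theorem for the Fairlie--Nuyts--Fubini--Nicolai $\Spin(7)$-instanton on $\R^8$. A variant shows that Oliveira's $\SO(3)$-instantons on the Bryant--Salamon manifolds $\Lambda^2_-(S^4)$ and $\Lambda^2_-(\CP^2)$ are unique and unobstructed.
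\end{abstract}

\tableofcontents

\section{Introduction}

On a manifold with holonomy $G_2$ or $\Spin(7)$, an instanton is a connection whose curvature 2-form lies in the holonomy algebra. Instantons solve the Yang--Mills equation, and Donaldson--Thomas \cite{DT} proposed using their moduli spaces to define invariants. Instantons on Euclidean space and on other asymptotically conical (AC) manifolds are local models for degenerations, so one would like to know all those with a given behaviour at infinity. This article solves that problem for several of the basic examples.

The oldest examples are the $\Spin(7)$-instanton on $\R^8$ of Fairlie--Nuyts \cite{FN} and Fubini--Nicolai \cite{FuN}, and the $G_2$-instanton on $\R^7$ of G\"unaydin--Nicolai \cite{GN}. We call both of them \emph{standard}. On the Bryant--Salamon manifolds \cite{BS}, Oliveira \cite{Ol} found instantons over $\Lambda^2_-(S^4)$ and $\Lambda^2_-(\CP^2)$, while Clarke \cite{Cl}, Lotay--Oliveira \cite{LO} and Stein--Turner \cite{ST} found instantons over $\R^4\times S^3$. These examples come from symmetry reduction, and they converge at infinity to the canonical connection $\Acan$ of a homogeneous link.

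Driscoll \cite{Dr} developed the deformation theory of AC $G_2$-instantons and computed the virtual dimensions of several of their moduli spaces. He deduced that an AC instanton on $\R^7$ with structure group $G_2$ and limit $\Acan$ is either standard or obstructed. He did not decide whether the second alternative occurs, or whether the standard instanton is itself unobstructed. Stein--Turner \cite{ST} proved a similarly conditional theorem on $\R^4\times S^3$, and Ghosh \cite{Gh} computed the virtual dimension on $\R^8$. Lotay--Madsen \cite{LM} list global uniqueness on $\R^7$, and even local uniqueness on $\R^8$, as open.

We prove uniqueness on $\R^7$ and $\R^8$ with no assumption on obstructions. Theorem~\ref{thm:main} says that an instanton is standard, up to translation, dilation and gauge, as soon as one sequence of its blow-downs converges smoothly to $\Acan$ on an annulus. No decay rate or curvature bound is assumed, and the structure group may be enlarged, for instance to $\SO(N)$ or $E_8$. Theorem~\ref{thm:BS} says that Oliveira's instantons are the only AC instantons with their structure group and limit. Theorem~\ref{thm:unob} says that the standard $G_2$-instanton and Oliveira's instantons are unobstructed. We do not treat $\R^4\times S^3$, where the result of \cite{ST} remains conditional.

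An index count cannot detect obstructed solutions, so we compare an arbitrary instanton directly with a symmetric connection. Along the radial direction an instanton is a gradient flow line of a Chern--Simons functional \cite{HILP,HN}. Weighting this functional by $r^6$ shows that instantons minimise an energy which involves only the radial derivative and one component of the curvature. Hardy's inequality then shows that the symmetric connection is the only minimiser with its asymptotics. The idea of bounding an energy excess by Hardy's inequality is taken from the work of J\"ager--Kaul \cite{JK} on harmonic maps and of Ignat--Nguyen--Slastikov--Zarnescu \cite{INSZ} on Ginzburg--Landau vortices.

Section~\ref{sec:prelim} fixes conventions. In Section~\ref{sec:eig} we find the few eigenvalues on the link that we need. These are essentially contained in \cite{CH,Dr,Gh}, and we give a short derivation that covers all our structure groups. Section~\ref{sec:asym} uses them to obtain an expansion at infinity. The monotonicity formula and the uniqueness theorem on Euclidean space are proved in Section~\ref{sec:std}, and their analogues on the Bryant--Salamon manifolds in Section~\ref{sec:BS}. In Section~\ref{sec:def} we linearise both formulas to show that the obstructions vanish, and we describe the moduli spaces.

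\section{Preliminaries}\label{sec:prelim}

\subsection{Homogeneous Links}

Throughout, $\Sigma=K/H$ is one of the \emph{spheres}
\[S^6=G_2/\SU(3),\qquad S^7=\Spin(7)/G_2,\]
or one of the \emph{twistor spaces}
\[\CP^3=\mathrm{Sp}(2)/(\mathrm{Sp}(1)\times \mathrm{U}(1)),\qquad \mathbb{F}_{1,2,3}=\SU(3)/T^2.\]
We put $n=\dim\Sigma+1$ and write $\mf k=\mf h\oplus\mf m$. The metric comes from a multiple of the Killing form, scaled so that the cone over $\Sigma$ is Ricci-flat. The facts in this subsection are standard; see \cite{CH,Dr,Gh,HN}.

When $n=7$, $\Sigma$ has a nearly K\"ahler structure $(J,\omega,\Omega)$ with $d\omega=3\operatorname{Im}\Omega$ and $d\operatorname{Re}\Omega=2\omega^2$. We set $P=\operatorname{Re}\Omega$, $\eta=\omega$ and $\sigma=2$. When $n=8$, $\Sigma$ has a $G_2$-structure $P$ with $dP=4{*P}$, and we set $\eta=P$ and $\sigma=3$. In both cases let
\[\kappa=1-\frac1\sigma,\qquad \tau=\frac2\sigma .\]
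Then $6\kappa=n-4$ and $d\eta=6\kappa\,{*P}$. In an orthonormal frame, $P_{ijk}P_{ljk}=2\sigma\delta_{il}$.

For a 2-form $F$ let $(F\hk P)_i=\frac12P_{ijk}F_{jk}$, and let $F^\circ$ be its component in $\mf{su}(3)$ if $n=7$, or in $\mf g_2$ if $n=8$. Let $\Lambda F=\langle F,\omega\rangle$ if $n=7$, and $\Lambda F=0$ if $n=8$. Then
\begin{align}
|F|^2&=|F^\circ|^2+\tfrac1\sigma|F\hk P|^2+\tfrac13|\Lambda F|^2,\label{eq:norm}\\
-{*}(F\wedge F\wedge\eta)&=|F^\circ|^2-\kappa|F\hk P|^2-\tfrac23|\Lambda F|^2.\label{eq:wedge}
\end{align}

Let $G$ be a compact Lie group with an invariant inner product on $\mf g$. A homomorphism $\lambda\colon H\to G$ defines a bundle $Q=K\times_\lambda G$ with a canonical connection $\Acan$. Its curvature is
\[\Fcan(X,Y)=-\lambda_*[X,Y]_{\mf h},\qquad X,Y\in\mf m,\]
and $\Fcan=\Fcan^\circ$. We write $\nabla$ for the canonical connection on any homogeneous bundle, and $d$ for $d_{\Acan}$. Invariant sections are parallel. On $T\Sigma$ the torsion of $\nabla$ is $\tau P$, so for $b\in\Omega^1(\Sigma,\operatorname{Ad}Q)$ we have
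\begin{equation}\label{eq:db}
(db)_{jk}=\nabla_jb_k-\nabla_kb_j+\tau P_{jkl}b_l .
\end{equation}
We abbreviate $\frac12[b\wedge b]$ to $b\wedge b$. The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Sigma)$.

We take Casimir operators to be non-negative. Their eigenvalues on irreducible representations $V$ of $K$ and $W$ of $H$ are denoted $C_V$ and $c_W$. The values we need are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|c|c|l}
$\Sigma$ & $c_{\mf m}$ & $c_{\mf h}$ & smallest values of $C_V$\\ \hline
$S^6$ & $4$ & $9$ & $0,\ 6,\ 12$, for $\dim V=1,\ 7,\ 14$\\
$S^7$ & $16/3$ & $32/3$ & $0,\ 7,\ 8,\ 40/3$, for $\dim V=1,\ 8,\ 7,\ 21$\\
twistor spaces & $4$ & & $0$ if $V$ is trivial, otherwise at least $5$
\end{tabular}
\end{center}
In every case $c_{\mf m}=8\kappa$. On the spheres, $c_{\mf m}$ is the least non-zero value of $c_W$.

\begin{definition}
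Let $\Sigma$ be a sphere. We call $\lambda$ \emph{elementary} if the $H$-module $\mf g$ is the sum of $\lambda_*\mf h\cong\mf h$, some copies of $\mf m$, and a trivial module.
\end{definition}

The inclusion $H\subset K$ is elementary. So are the standard inclusions $H\subset G_2\subset\SO(N)$ for $N\geq7$, and $H\subset G_2\subset G_2\times F_4\subset E_8$. On the spheres we always assume that $\lambda$ is elementary.

On the twistor spaces, $\mf m=\mf m_1\oplus\mf m_2$ is the sum of the vertical plane and the horizontal 4-space. There we always take $G=\SO(3)$, with $\lambda$ given by the action of $H$ on $\R\oplus\mf m_1$, so that $\mf g\cong\R\oplus\mf m_1$. When $\lambda$ lifts to $\SU(2)$, everything applies equally to that group.

\subsection{Instantons on the Cone}

Put $r=e^t$. The cone over $\Sigma$ carries the $G_2$-structure $r^2dr\wedge\omega+r^3\operatorname{Im}\Omega$, or the $\Spin(7)$-structure $r^3dr\wedge P+r^4{*P}$. A connection in temporal gauge is a path $B(t)$ of connections on $\Sigma$. We write $F_B$ for the curvature of $B(t)$ on $\Sigma$, and a dot for $\partial_t$. The instanton equation is
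\begin{equation}\label{eq:flow}
\dot B+F_B\hk P=0,\qquad \Lambda F_B=0 .
\end{equation}

For a connection $B$ on $\Sigma$ define
\begin{equation}\label{eq:W}
\cW(B)=-\int_\Sigma\langle F_B\wedge F_B\rangle\wedge\eta=\|F_B^\circ\|^2-\kappa\|F_B\hk P\|^2-\tfrac23\|\Lambda F_B\|^2 .
\end{equation}
If $B=A+a$ and $E=F_B-F_A=d_Aa+a\wedge a$, the Chern--Simons transgression formula reads
\begin{equation}\label{eq:trans}
d\big\langle a\wedge(d_Aa+\tfrac23a\wedge a)\big\rangle=\langle E\wedge E\rangle+2\langle F_A\wedge(a\wedge a)\rangle .
\end{equation}
Also $d\langle a\wedge F_A\rangle=\langle d_Aa\wedge F_A\rangle$. Set
\[S(A,a)=-\big(a,(d_Aa+\tfrac23a\wedge a)\hk P\big).\]
Stokes' theorem and $d\eta=6\kappa\,{*P}$ give
\begin{equation}\label{eq:Wdiff}
\cW(A+a)-\cW(A)=6\kappa\big(S(A,a)-2(a,F_A\hk P)\big).
\end{equation}
In particular, along any path,
\begin{equation}\label{eq:Wdot}
\frac{d}{dt}\cW(B)=-12\kappa(\dot B,F_B\hk P).
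\end{equation}

The notation $O(e^{\mu t})$ always means a bound, as $t\to\infty$, on a section and on each of its derivatives, measured in the cylindrical metric on $\R\times\Sigma$. A connection $B$ is \emph{AC with rate $\mu<0$} and limit $\Acan$ if $B-\Acan=O(e^{\mu t})$ for some identification of bundles over the end. This agrees with \cite{Dr}. Solving an ODE from $t=\infty$ gives a gauge transformation $1+O(e^{\mu t})$ which puts $B$ in temporal gauge. This preserves the rate, and we extend the gauge inwards by radial parallel transport.

The temporal gauge is then defined on $M\setminus Z$, where either $M=\R^n$ and $Z$ is the origin, or $M=\Lambda^2_-(N)$ and $Z$ is the zero section. We shall use two simple facts about $Z$.
\begin{enumerate}
\item[(Z1)] Polar coordinates about $Z$ give a smooth map $[0,\infty)\times\Sigma\to M$. So if $B$ is smooth on $M$, then $B(t)$ converges in $C^\infty(\Sigma)$ as we approach $Z$. If $Z$ is a point, the limit is flat.
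\item[(Z2)] Consider a vector bundle with a smooth connection over $M$. A bounded section over $M\setminus Z$ whose covariant derivative extends smoothly to $M$ itself extends smoothly. Indeed, $Z$ has codimension at least 3, so the equation for the derivative holds across $Z$ in the sense of distributions. In particular, an isomorphism over $M\setminus Z$ between two smooth connections on $M$ extends over $Z$.
\end{enumerate}

\subsection{The Standard Instantons}

By Wang's theorem \cite{Wa}, the invariant connections on $Q$ are $\Acan+u$ with $u\in\Hom_H(\mf m,\mf g)$. The curvature of such a connection is
\[(X,Y)\mapsto[uX,uY]-\lambda_*[X,Y]_{\mf h}-u[X,Y]_{\mf m}.\]
It therefore is flat if and only if $\lambda_*\oplus u\colon\mf k\to\mf g$ is a Lie algebra homomorphism.

Let $\Sigma$ be a sphere, let $G=K$, and let $u_0\colon\mf m\to\mf k$ be the inclusion. The \emph{standard instanton} is
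\[\Astd=\Acan+\frac{u_0}{1+r^2}.\]
It extends smoothly over the origin of $\R^n$ \cite{HILP,HN}.

\section{Eigenvalues on the Link}\label{sec:eig}

\subsection{A Curvature Bound}

Define a symmetric bundle endomorphism $\cR$ of $T^*\Sigma\otimes\operatorname{Ad}Q$ by
\[\langle\cR b,b\rangle=2\langle\Fcan,b\wedge b\rangle .\]

\begin{lemma}\label{lem:R}
If $W$ is an irreducible summand of $\mf g$, then on $\mf m^*\otimes W$ we have
\[\cR=\tfrac12(\Cas_H-c_{\mf m}-c_W).\]
Consequently $\cR u=-8\kappa u$ for every invariant $u$. Moreover $\cR\geq-9\kappa$ on the spheres, and $\cR\geq-4$ on the twistor spaces.
\end{lemma}

\begin{proof}
Let $I_\alpha$ be an orthonormal basis of $\mf h$, and let $\rho_1,\rho_2$ be the actions of $\mf h$ on the two factors of $\mf m^*\otimes\mf g$. We have $\Fcan(e_j,e_k)=-\sum_\alpha\langle[I_\alpha,e_j],e_k\rangle\lambda_*I_\alpha$. Hence
\[\langle\cR b,b\rangle=\sum_{j,k}\langle\Fcan(e_j,e_k),[b_j,b_k]\rangle=\sum_\alpha\langle\rho_1(I_\alpha)b,\rho_2(I_\alpha)b\rangle ,\]
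which is the stated formula.

An invariant $u$ is killed by $\Cas_H$ and takes values in summands with $c_W=c_{\mf m}$. So $\cR u=-c_{\mf m}u$. If $c_W\le c_{\mf m}$, then $\cR\geq-c_{\mf m}=-8\kappa$. The only other case is $W=\mf h$ on a sphere. Then $\mf m^*\otimes\mf h$ has no trivial summand, so $\Cas_H\geq c_{\mf m}$ and $\cR\geq-\frac12c_{\mf h}$. This bound is $-\frac92=-9\kappa$ on $S^6$, and $-\frac{16}{3}>-9\kappa$ on $S^7$.
\end{proof}

\subsection{A Casimir Formula}

The linearisation of the first equation in \eqref{eq:flow} at $\Acan$ is $\dot b=\cL b$, where by \eqref{eq:db}
\[\cL b=-db\hk P=-\curl b-2b,\qquad (\curl b)_i=P_{ijk}\nabla_jb_k .\]
Since $d{*P}=0$ and $\Fcan\wedge{*P}=0$, the operator $\cL$ is symmetric and $d^*\cL=0$. It commutes with $K$ and respects the splitting of $\mf g$ into irreducible summands $W$. By the Peter--Weyl theorem, it therefore has an orthonormal basis of eigenforms, each lying in the isotypic component of some $V$ and taking values in some $W$. We say that such a form has \emph{type} $(V,W)$.

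Comparing the quadratic terms of \eqref{eq:W} and \eqref{eq:Wdiff} at $\Acan$ gives, for every $b$,
\begin{equation}\label{eq:hess}
\|(db)^\circ\|^2+(\cR b,b)=\kappa\|\cL b\|^2+6\kappa(\cL b,b)+\tfrac23\|\Lambda db\|^2 .
\end{equation}
For $n=7$, the next lemma is a form of a result of Charbonneau--Harland \cite{CH}.

\begin{lemma}\label{lem:cas}
Let $b\neq0$ have type $(V,W)$, with $\cL b=\nu b$, $d^*b=0$ and $\Lambda db=0$. Then
\[\nu(\nu+6\kappa+\tau)=C_V-c_W .\]
Here $6\kappa+\tau$ equals $4$ if $n=7$ and $\frac{14}{3}$ if $n=8$.
\end{lemma}

\begin{proof}
Squaring \eqref{eq:db} gives
\[\|db\|^2=\|\nabla b\|^2-\sum_{j,k}(\nabla_jb_k,\nabla_kb_j)+2\tau(\curl b,b)+2\tau\|b\|^2 .\]
We integrate the second term by parts, using $d^*b=0$ and the Ricci identity
\[\nabla^2_{jk}-\nabla^2_{kj}=-(\rho_1+\rho_2)([e_j,e_k]_{\mf h})-\tau P_{jkl}\nabla_l .\]
As in the proof of Lemma~\ref{lem:R}, the term becomes $c_{\mf m}\|b\|^2+(\cR b,b)-\tau(\curl b,b)$. Since $\curl b=-(\nu+2)b$, we obtain
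\[\|db\|^2=\|\nabla b\|^2+(c_{\mf m}-\tau\nu)\|b\|^2+(\cR b,b).\]
For the canonical connection, $\nabla^*\nabla=\Cas_K-\Cas_H$. On $b$ this equals $C_V-c_{\mf m}-c_W-2\cR$, by Lemma~\ref{lem:R}. Thus
\[\|db\|^2+(\cR b,b)=(C_V-c_W-\tau\nu)\|b\|^2 .\]
By \eqref{eq:norm} and \eqref{eq:hess}, the left side is also $(\nu^2+6\kappa\nu)\|b\|^2$.
\end{proof}

For $p\in\R^n$ let $p^\top$ be its tangential part along $S^{n-1}$, and put $b_p=\iota_{p^\top}\Fcan$. Contracting $p$ with the curvature of the conical connection $\Acan$ on $\R^n\setminus\{0\}$ gives $e^{-t}b_p$. This is an infinitesimal translation, so it solves the linearised equation. Hence $\cL b_p=-b_p$.

\begin{proposition}\label{prop:spec}
The eigenvalues of $\cL$ in $(-4,0)$ have finite multiplicity, and they lie in $\{-1,-2,-3\}$. The $-2$ eigenspace consists of the invariant forms. On the spheres the $-1$ eigenspace is $\{b_p:p\in\R^n\}$. On the twistor spaces, neither $-1$ nor $-3$ is an eigenvalue.
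\end{proposition}

\begin{proof}
Let $b$ be an eigenform of type $(V,W)$ with eigenvalue $\nu\in(-4,0)$. From $d^*\cL=0$ we get $d^*b=0$. If $n=7$ then $J$ anticommutes with $\curl$, so $Jb$ is an eigenform with eigenvalue $-4-\nu\neq0$. Hence $\Lambda db=\pm d^*Jb=0$. Lemma~\ref{lem:cas} now applies and gives $C_V<c_W$.

If $V$ is trivial then $b$ is invariant, hence parallel, and $\nu=-2$. On the twistor spaces there is no other possibility. On the spheres, the table leaves two more cases, both with $W=\mf h$.

The first is $V=\R^n$, which restricts to $\R\oplus\mf m$. By Frobenius reciprocity, its multiplicity is $\dim\Hom_H(\mf m,\mf m^*\otimes\mf h)$. This is 2 on $S^6$ and 1 on $S^7$. These copies are exhausted by the forms $b_p$, with $\nu=-1$, and on $S^6$ the forms $Jb_p$, with $\nu=-3$.

The second is $n=8$ and $\dim V=7$, so that $V$ restricts to $\mf m$. Then $b$ takes values in the summand $\mf m\subset\mf m^*\otimes\mf h$, and $\cR b=-\frac{16}{3}b$. Also $(db)^\circ=0$, because $\mf g_2\otimes\mf g_2$ has no 7-dimensional summand. So \eqref{eq:hess} gives $\nu^2+6\nu+8=0$, while Lemma~\ref{lem:cas} gives $\nu(\nu+\frac{14}{3})=-\frac83$. The only common root is $-4$, which is outside our interval.
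\end{proof}

\begin{corollary}\label{cor:rigid}
On the spheres there is a constant $C$ such that $\|b\|_{L^2_1}\le C(\|\cL b\|+\|\Lambda db\|)$ whenever $d^*b=0$.
\end{corollary}

\begin{proof}
By \eqref{eq:norm}, \eqref{eq:hess} and the ellipticity of $d+d^*$, the estimate holds with an extra term $C\|b\|$ on the right. By Rellich's lemma, it remains to show that $\cL b=0$, $\Lambda db=0$ and $d^*b=0$ imply $b=0$. We may assume $b$ has type $(V,W)$. If $b\ne0$, Lemma~\ref{lem:cas} gives $C_V=c_W$, and the table forces $V$ to be trivial. But then $\cL b=-2b$, a contradiction.
\end{proof}

\section{Asymptotics of Instantons}\label{sec:asym}

\subsection{From Tangent Cones to Decay Rates}

In this subsection $\Sigma$ is a sphere.

\begin{definition}
An instanton $B$ on $\R^n$ has $\Acan$ as a \emph{tangent cone at infinity} if the following holds for some sequence $t_j\to\infty$. The restrictions of $B$ to $[t_j,t_j+1]\times\Sigma$, shifted to $[0,1]\times\Sigma$, converge smoothly to $\Acan$ after bundle isomorphisms.
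\end{definition}

Every AC instanton with limit $\Acan$ has this property. We prove the converse by the method of Simon \cite{Si}, which Yang \cite{Ya} applied to Yang--Mills connections with quadratic curvature decay. For a connection $B$ on $Q$, let $\delta(B)$ be the infimum of $\|g^*B-\Acan\|_{C^1}$ over gauge transformations $g$. This is gauge invariant, and continuous under smooth convergence.

\begin{lemma}\label{lem:loj}
There are $\epsilon_0,C>0$ such that if $\delta(B)\le\epsilon_0$ and $\Lambda F_B=0$, then
\[|\cW(B)-\cW(\Acan)|\le C\|F_B\hk P\|^2 .\]
If in addition $F_B\hk P=0$, then $B$ is gauge equivalent to $\Acan$.
\end{lemma}

\begin{proof}
By the slice theorem we may assume that $B=\Acan+b$, with $d^*b=0$ and $\|b\|_{C^0}\le C\epsilon_0$. Then $\cL b=(b\wedge b-F_B)\hk P$ and $\Lambda db=-\Lambda(b\wedge b)$. For small $\epsilon_0$, Corollary~\ref{cor:rigid} gives $\|b\|_{L^2_1}\le C\|F_B\hk P\|$. Both claims follow, the first by \eqref{eq:Wdiff}.
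\end{proof}

We use two standard facts about smooth Yang--Mills connections \cite{Na,Uh}. The first is $\epsilon$-regularity: if $\rho^{4-n}\int|F|^2$ is sufficiently small on a Euclidean ball of radius $\rho$, then $\rho^2|F|\le C$ on the concentric ball of half the radius. The second is that a uniform bound on $F$ gives interior bounds on all its covariant derivatives, and smooth subsequential convergence modulo gauge.

\begin{proposition}\label{prop:rate}
If an instanton $B$ on $\R^n$ has $\Acan$ as a tangent cone at infinity, then it is AC with limit $\Acan$ and some rate $\mu<0$.
\end{proposition}

\begin{proof}
Work in temporal gauge. We have $\cW(B(t_j))\to\cW(\Acan)$, so \eqref{eq:flow} and \eqref{eq:Wdot} give
\begin{equation}\label{eq:tail}
12\kappa\int_t^\infty\|\dot B\|^2=\cW(\Acan)-\cW(B(t))<\infty .
\end{equation}
By \eqref{eq:norm} and \eqref{eq:W}, $\|F_B\|^2=\cW(B)+\|\dot B\|^2$. Hence $\int_t^{t+1}\|F_B\|^2$ is bounded as $t\to\infty$.

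\emph{Step 1.} Suppose that $s_j\to\infty$ and that $\sup_\Sigma|F_{B(s_j)}|$ is bounded. We claim that the curvature of $B$ is bounded on $[s_j-1,s_j+1]\times\Sigma$, uniformly in $j$. The Yang--Mills equation gives $\ddot B+6\kappa\dot B=d_B^*F_B$. So for any function $\chi$ on $\Sigma$,
\[\frac{d}{dt}\int_\Sigma\chi\big(|F_B|^2-|\dot B|^2\big)=\int_\Sigma\Big(12\kappa\chi|\dot B|^2-2\langle F_B,d\chi\wedge\dot B\rangle\Big).\]
By \eqref{eq:tail} and Cauchy--Schwarz, the right side tends to zero in $L^1([s_j-2,s_j+2])$. Take for $\chi$ finitely many cut-off functions of balls of radius comparable to $\rho$. We find that the energy of $B$ in any ball of radius $\rho$ centred in $[s_j-1,s_j+1]\times\Sigma$ is at most $C\rho^n+o(1)$ as $j\to\infty$, with $C$ independent of $\rho$. Fixing $\rho$ small and applying $\epsilon$-regularity proves the claim.

\emph{Step 2.} We show that $\delta(B(t))\to0$. If not, then since $\delta(B(t_j))\to0$, there are $\epsilon\in(0,\epsilon_0)$ and $s_j\to\infty$ with $\delta(B(s_j))=\epsilon$. By Step 1, a subsequence of the shifts of $B$ by $s_j$ converges smoothly modulo gauge on $(-1,1)\times\Sigma$. By \eqref{eq:tail}, the limit is independent of $t$. It is therefore a connection on $\Sigma$ with $F\hk P=0$, $\Lambda F=0$ and $\delta=\epsilon$. This contradicts Lemma~\ref{lem:loj}.

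\emph{Step 3.} For large $t$, Lemma~\ref{lem:loj} and \eqref{eq:tail} give $\int_t^\infty\|\dot B\|^2\le C\|\dot B(t)\|^2$. So this integral decays exponentially. By Step 2 the curvature is bounded on the end, and hence so is each of its covariant derivatives. By interpolation, there is $\mu<0$ such that each covariant derivative of $\dot B$ is bounded by a multiple of $e^{\mu t}$. Integrating in $t$, with induction on the number of derivatives, gives $B=B_\infty+O(e^{\mu t})$. By Lemma~\ref{lem:loj}, $B_\infty$ is gauge equivalent to $\Acan$.
\end{proof}

\subsection{Asymptotic Expansions}

\begin{lemma}\label{lem:ode}
Let $\Sigma$ be any of our links. Suppose that $b=O(e^{\mu t})$ with $\mu<0$, and that $\dot b-\cL b=O(e^{\mu't})$, where $\mu'\in(-4,0)$ is not an eigenvalue of $\cL$. Then there are forms $z_\nu$ with $\cL z_\nu=\nu z_\nu$ such that
\[b=\sum_{\mu'<\nu\le\mu}e^{\nu t}z_\nu+O(e^{\mu't}).\]
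\end{lemma}

\begin{proof}
Put $R=\dot b-\cL b$, and let $\Pi_\pm$ be the spectral projections of $\cL$ above and below $\mu'$. By Proposition~\ref{prop:spec}, $\mu'$ has positive distance from the spectrum. The projections commute with the elliptic operator $\Cas_K$, which we may use to define Sobolev norms. Thus
\[\Pi_-b(t)=e^{(t-t_0)\cL}\Pi_-b(t_0)+\int_{t_0}^te^{(t-s)\cL}\Pi_-R(s)\,ds\qquad\text{and}\qquad\int_t^\infty e^{(t-s)\cL}\Pi_+R(s)\,ds\]
are bounded by multiples of $e^{\mu't}$ in every Sobolev norm. The sum of the second expression and $\Pi_+b$ solves the homogeneous equation. Its growth bound allows only eigenvalues in $(\mu',\mu]$. The $t$-derivatives of the remainder are estimated from the equation.
\end{proof}

\begin{proposition}\label{prop:exp}
Let $B$ be an AC instanton on $\R^n$ with limit $\Acan$. After a translation, and in temporal gauge,
\begin{equation}\label{eq:exp}
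B=\Acan+e^{-2t}w+e^{-3t}z+O(e^{-7t/2}),
\end{equation}
where $w$ is invariant and $\cL z=-3z$. No translation is needed if $B$ has rate less than $-1$.
\end{proposition}

\begin{proof}
Write $B=\Acan+b$. If $b=O(e^{\mu t})$, then \eqref{eq:flow} gives $\dot b-\cL b=-(b\wedge b)\hk P=O(e^{2\mu t})$. Finitely many applications of Lemma~\ref{lem:ode} and Proposition~\ref{prop:spec} give
\[b=e^{-t}b_p+O(e^{-3t/2})\]
for some $p\in\R^n$. If the rate is less than $-1$, then $p=0$.

Pull back by $x\mapsto x+q$, and identify fibres by $\Acan$-parallel transport along the segments from $x$ to $x+q$. This changes $\Acan$ by $e^{-t}b_q+O(e^{-2t})$, and changes $e^{-t}b_p$ by $O(e^{-2t})$. Taking $q=-p$ produces an instanton with rate $-\frac32$, which we put back in temporal gauge. Lemma~\ref{lem:ode} with $\mu'=-\frac52$ improves the rate to $-2$. One more application, with $\mu'=-\frac72$, gives \eqref{eq:exp}.
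\end{proof}

\section{Uniqueness of the Standard Instanton}\label{sec:std}

In this section $\Sigma$ is a sphere and $\lambda$ is elementary.

\subsection{A Monotonicity Formula}

We first construct a comparison connection for each possible coefficient $w$ in \eqref{eq:exp}. If $u$ is an invariant 1-form, then $(u\wedge u)^\circ$ is an invariant element of $\mf h^*\otimes\mf g$. Since $\mf h$ occurs only once in $\mf g$, this element is a multiple of $\Fcan$. By Lemma~\ref{lem:R},
\[(u\wedge u)^\circ=-\frac{4\kappa|u|^2}{|\Fcan|^2}\Fcan .\]
So if $w\ne0$, we can write $w=cu$ with $c>0$ and $(u\wedge u)^\circ=-\Fcan$. If $w=0$, we put $c=0$ and $u=0$. Define
\begin{equation}\label{eq:ref}
A=\Acan+fu,\qquad f=\frac{c}{c+e^{2t}} .
\end{equation}
By \eqref{eq:db}, $du=\tau\,\iota_uP$ has no $\circ$-component. Therefore
\begin{equation}\label{eq:f}
F_A^\circ=(1-f^2)\Fcan,\qquad \dot f=2f^2-2f,\qquad \ddot f+6\dot f=-8f(1-f^2).
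\end{equation}
The connection $A$ need not be an instanton. However,
\begin{equation}\label{eq:almost}
\dot A+F_A\hk P=f^2\big(2u+(u\wedge u)\hk P\big)=O(e^{-4t}).
\end{equation}
We measure the failure of a path $B$ to solve \eqref{eq:flow} by
\[\cD(B)=\kappa\|\dot B+F_B\hk P\|^2+\tfrac23\|\Lambda F_B\|^2\geq0 .\]

\begin{proposition}\label{prop:mono}
Let $A$ be given by \eqref{eq:ref}, and let $B=A+a$ be any smooth path of connections on $Q$. Then the function
\[\cQ(t)=\kappa e^{6t}\Big(S(A,a)+3\|a\|^2-2(a,\dot A+F_A\hk P)\Big)\]
satisfies
\[e^{-6t}\dot\cQ\ \geq\ \kappa\|\dot a+3a\|^2+\cD(A)-\cD(B).\]
\end{proposition}

\begin{proof}
By \eqref{eq:Wdiff},
\begin{equation}\label{eq:Q}
\cQ=\tfrac16e^{6t}\big(\cW(B)-\cW(A)\big)-2\kappa e^{6t}\dot f\,(u,a)+3\kappa e^{6t}\|a\|^2 .
\end{equation}
We differentiate the three terms in turn.

Put $\mathcal E(B)=\kappa\|\dot B\|^2+\|F_B^\circ\|^2$. Equations \eqref{eq:W} and \eqref{eq:Wdot} give the Bogomolny identity
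\begin{equation}\label{eq:bog}
e^{-6t}\frac{d}{dt}\Big(\tfrac16e^{6t}\cW(B)\Big)=\cW(B)-2\kappa(\dot B,F_B\hk P)=\mathcal E(B)-\cD(B).
\end{equation}
The same identity holds for $A$.

Let $E=F_B-F_A=da+f[u\wedge a]+a\wedge a$. Since $\Acan$ is Yang--Mills, $(\Fcan,da)=0$. By Lemma~\ref{lem:R}, $(\Fcan,[u\wedge a])=(\cR u,a)=-8\kappa(u,a)$. Using \eqref{eq:f}, we get
\begin{align*}
\mathcal E(B)-\mathcal E(A)&=\kappa\|\dot a\|^2+2\kappa\dot f\,(u,\dot a)+\|E^\circ\|^2+2(1-f^2)(\Fcan,E)\\
&=\kappa\|\dot a\|^2+\|E^\circ\|^2+(1-f^2)(\cR a,a)+2\kappa\Big(\dot f\,(u,\dot a)-8f(1-f^2)(u,a)\Big).
\end{align*}
By the last equation in \eqref{eq:f}, the final term equals $e^{-6t}\frac{d}{dt}\big(2\kappa e^{6t}\dot f\,(u,a)\big)$. It cancels against the derivative of the second term of \eqref{eq:Q}.

For the third term we use the identity behind Hardy's inequality,
\[\|\dot a\|^2+e^{-6t}\frac{d}{dt}\big(3e^{6t}\|a\|^2\big)=\|\dot a+3a\|^2+9\|a\|^2 .\]
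Altogether,
\[e^{-6t}\dot\cQ=\kappa\|\dot a+3a\|^2+\cD(A)-\cD(B)+\|E^\circ\|^2+\Big(9\kappa\|a\|^2+(1-f^2)(\cR a,a)\Big).\]
The last bracket is non-negative, because $0\le f\le1$ and $\cR\geq-9\kappa$.
\end{proof}

\begin{remark}
No smallness of $a$ is needed: the terms of higher order in $a$ all sit inside squares. On $S^6$ the Hardy constant $9\kappa=\frac92$ coincides with the curvature bound of Lemma~\ref{lem:R}. The borderline forms are the $-3$ eigenforms $Jb_p$.
\end{remark}

\subsection{A Uniqueness Theorem}

\begin{theorem}\label{thm:main}
Let $n=7$ or $8$, let $G$ be a compact Lie group, and let $\lambda\colon H\to G$ be elementary. Let $B$ be a smooth instanton on a principal $G$-bundle over $\R^n$ which has $\Acan$ as a tangent cone at infinity. Then $\lambda$ extends to a homomorphism $\hat\lambda\colon K\to G$ such that, after a translation and a dilation, $B$ is isomorphic to the connection induced from $\Astd$ by $\hat\lambda$.

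In particular, if $G=K$ and $\lambda$ is the inclusion, then $B$ is the standard instanton up to translation, dilation and gauge.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:rate} and~\ref{prop:exp}, we may assume that $B$ is in temporal gauge and has the expansion \eqref{eq:exp}. Let $A$ be the connection \eqref{eq:ref} determined by $w$. Since $fu=e^{-2t}w+O(e^{-4t})$,
\[a=B-A=e^{-3t}z+O(e^{-7t/2}),\qquad \cL z=-3z .\]
It follows that $S(A,a)=e^{-6t}(z,\cL z)+O(e^{-13t/2})$. By \eqref{eq:almost}, $(a,\dot A+F_A\hk P)=O(e^{-7t})$. Hence
\[\lim_{t\to\infty}\cQ(t)=\kappa(z,\cL z+3z)=0 .\]
As $t\to-\infty$, the path $B(t)$ converges in $C^\infty(\Sigma)$ by (Z1). So does $A(t)$, and $\dot A\to0$. The factor $e^{6t}$ therefore gives $\cQ(t)\to0$ at this end too.

Since $\cD(B)=0$, Proposition~\ref{prop:mono} shows that $\cQ$ is non-decreasing. So $\cQ\equiv0$, and the same proposition gives $\dot a+3a=0$. As $a$ is bounded when $t\to-\infty$, we conclude that $a=0$. Thus $B=A$.

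By (Z1), the limit of $A(t)$ as $t\to-\infty$ is flat. Since $\Acan$ is not flat, $c>0$, and the limit is $\Acan+u$. Flatness means that $\lambda_*\oplus u$ is a Lie algebra homomorphism. Because $K$ is simply connected and $H$ is connected, it integrates to an extension $\hat\lambda$ of $\lambda$. After a dilation $c=1$, and then $B$ is the connection induced from $\Astd$ on $\R^n\setminus\{0\}$. This isomorphism extends over the origin by (Z2).

If $G=K$, then $\hat\lambda$ is an automorphism of $G_2$ or $\Spin(7)$. It is therefore inner, which proves the last statement.
\end{proof}

\begin{remark}
Some condition on $\lambda$ is necessary. Take $G=K\times K$ with $\lambda$ diagonal. The product of two standard instantons with different centres is AC with limit $\Acan$, but it is not of the form given in the theorem.
\end{remark}

\section{Uniqueness over the Bryant--Salamon Manifolds}\label{sec:BS}

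\subsection{Oliveira's Instantons}

Let $N$ be $S^4$ or $\CP^2$, let $\Sigma$ be its twistor space, and let $M=\Lambda^2_-(N)$. Subscripts 1 and 2 denote vertical and horizontal parts. Thus $\omega=\omega_1+\omega_2$, and we put $\Lambda_iF=\langle F,\omega_i\rangle$. The form $P$ has one vertical and two horizontal indices, and
\[d\omega_1={*P},\qquad d\omega_2=2\,{*P}.\]
The complement of the zero section in $M$ is $(0,\infty)\times\Sigma$. Set $\theta=1-e^{-4t}$. Up to scale, the Bryant--Salamon structure and its metric are
\[\varphi=e^{3t}\Big(dt\wedge(\theta^{1/2}\omega_1+\theta^{-1/2}\omega_2)+\theta^{1/2}\operatorname{Im}\Omega\Big),\qquad g=e^{2t}\big(\theta^{-1}dt^2+\theta g_1+g_2\big).\]
Here $e^{4t}=1+s^2$, where $s$ is the fibre norm used in \cite{Ol,Dr}. Writing \eqref{eq:flow} in an orthonormal frame for $g$, we find that the instanton equation in temporal gauge is
\begin{equation}\label{eq:BSflow}
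\dot B_1+\theta\dot B_2+F_B\hk P=0,\qquad \Lambda_1F_B+\theta\Lambda_2F_B=0 .
\end{equation}

The orthogonal complement of $\ker\lambda_*$ in $\mf h$ is a line, which acts with weights $2,-1,-1$ on $\mf m^{1,0}$. Hence
\[\Fcan=(2\omega_1-\omega_2)\otimes T\]
for a non-zero invariant section $T$ of $\operatorname{Ad}Q$. The invariant 1-forms $v$ are vertical. They form a plane, which the gauge transformations $\exp(\R T)$ rotate. The form $v\wedge v$ is a multiple of $\omega_1\otimes T$, and $2\langle\Fcan,v\wedge v\rangle=-4|v|^2$ by Lemma~\ref{lem:R}. So the solutions of $v\wedge v=-2\omega_1\otimes T$ form a circle $\mathcal C$.

The connection $\Acan+e^{-2t}v$ has curvature $\Fcan+e^{-2t}\iota_vP+e^{-4t}v\wedge v$. It always solves the first equation in \eqref{eq:BSflow}, and it solves the second if and only if $v\in\mathcal C$. The connections
\begin{equation}\label{eq:oliv}
A=\Acan+e^{-2t}u,\qquad u\in\mathcal C,
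\end{equation}
are isomorphic to one another and extend smoothly over the zero section. They are \emph{Oliveira's instantons} \cite[Theorems 5 and 8]{Ol}.

\subsection{A Monotonicity Formula and Uniqueness}

\begin{proposition}\label{prop:BSmono}
Let $A$ be given by \eqref{eq:oliv}, and suppose that $B=A+a$ solves \eqref{eq:BSflow}. Put $m=e^{4t}\theta^{1/2}$ and $S=S(A,a)$. Then
\[\frac{d}{dt}\Big(m\big(S+2\|a_1\|^2\big)\Big)\ \geq\ m\Big(\|\dot a_1+2a_1\|^2+\tfrac32\theta\|\dot a_2\|^2\Big).\]
The same inequality holds if $a$ solves the linearisation of \eqref{eq:BSflow} at $A$ and $S=-(a,d_Aa\hk P)$.
\end{proposition}

\begin{proof}
For a 2-form $F$, let $F'$ be its primitive $(1,1)$-component in $\Lambda^2\mf m_2^*$, and let $F''$ be its $(1,1)$-component in $\mf m_1^*\wedge\mf m_2^*$. In an adapted frame, \eqref{eq:wedge} splits into the two identities
\begin{align}
-{*}(F\wedge F\wedge\omega_1)&=|F'|^2-\tfrac12|(F\hk P)_1|^2-\tfrac12|\Lambda_2F|^2,\label{eq:w1}\\
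-{*}(F\wedge F\wedge\omega_2)&=|F''|^2-\tfrac12|(F\hk P)_2|^2-2\langle\Lambda_1F,\Lambda_2F\rangle .\label{eq:w2}
\end{align}
The curvature of $A$ satisfies
\[F_A'=F_A''=0,\qquad F_A\hk P=-\dot A,\qquad\Lambda_1F_A=2\theta T,\qquad\Lambda_2F_A=-2T,\]
and $\dot A$ is vertical. The difference $E=F_B-F_A$ satisfies
\[E\hk P=-\dot a_1-\theta\dot a_2,\qquad\Lambda_1E=-\theta\Lambda_2E .\]
Put $X=(\dot A,(a\wedge a)\hk P)$ and $Y_i=(T,\Lambda_i(a\wedge a))$. Wedge \eqref{eq:trans} with $\omega_1$, and then with $\omega_2$, and integrate by parts. Using \eqref{eq:w1}, \eqref{eq:w2} and their polarisations, we obtain
\begin{align*}
S&=\|E'\|^2-\tfrac12\|\dot a_1\|^2-\tfrac12\|\Lambda_2E\|^2+X+2Y_2,\\
2S&=\|E''\|^2-\tfrac12\theta^2\|\dot a_2\|^2+2\theta\|\Lambda_2E\|^2-4\theta Y_2+4Y_1 .
\end{align*}
Differentiating the definition of $S$ gives
\[\dot S=-2(\dot a,E\hk P)-2X=2\|\dot a_1\|^2+2\theta\|\dot a_2\|^2-2X .\]
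Now $\dot m=(2+2\theta^{-1})m$. So we add twice the first identity and $\theta^{-1}$ times the second to the formula for $\dot S$. The terms $X$ and $Y_2$ cancel, leaving
\[m^{-1}\frac{d}{dt}(mS)=\|\dot a_1\|^2+\tfrac32\theta\|\dot a_2\|^2+2\|E'\|^2+\theta^{-1}\|E''\|^2+\|\Lambda_2E\|^2+4\theta^{-1}Y_1 .\]
By Lemma~\ref{lem:R}, $4Y_1=2(\Fcan,a_1\wedge a_1)=(\cR a_1,a_1)\geq-4\|a_1\|^2$. Adding
\[m^{-1}\frac{d}{dt}\big(2m\|a_1\|^2\big)=(4+4\theta^{-1})\|a_1\|^2+4(a_1,\dot a_1)\]
gives the inequality.

In the linear case the computation is the same, with $E=d_Aa$ and with the quadratic part of \eqref{eq:trans}.
\end{proof}

\begin{theorem}\label{thm:BS}
Let $B$ be a smooth $G_2$-instanton on any principal $\SO(3)$-bundle over $\Lambda^2_-(S^4)$ or $\Lambda^2_-(\CP^2)$. Suppose that $B$ is AC with limit $\Acan$ and some rate $\mu<0$. Then in temporal gauge $B$ has the form \eqref{eq:oliv}. In particular, it is isomorphic to Oliveira's instanton.
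\end{theorem}

\begin{proof}
Write $B=\Acan+b$ in temporal gauge. By \eqref{eq:BSflow},
\[\dot b-\cL b=O(e^{2\mu t})+O(e^{(\mu-4)t}).\]
Repeated use of Lemma~\ref{lem:ode} and Proposition~\ref{prop:spec} gives $b=e^{-2t}v+O(e^{-3t})$, with $v$ invariant.

Choose any $u\in\mathcal C$, let $A$ be given by \eqref{eq:oliv}, and put $w=v-u$. Then $a=B-A=e^{-2t}w+O(e^{-3t})$. The form $w$ is vertical and satisfies $\cL w=-2w$. Hence, as $t\to\infty$,
\[m\big(S+2\|a_1\|^2\big)\to(w,\cL w)+2\|w\|^2=0 .\]
As $t\to0$ we have $m\to0$, while $S$ and $\|a\|$ stay bounded by (Z1). Proposition~\ref{prop:BSmono} therefore forces $\dot a_1=-2a_1$ and $\dot a_2=0$.

It follows that $a=e^{-2t}w$, so $B=\Acan+e^{-2t}v$. The second equation in \eqref{eq:BSflow} then gives $v\in\mathcal C$. The resulting isomorphism with Oliveira's instanton extends over the zero section by (Z2).
\end{proof}

\section{An Application to Deformation Theory}\label{sec:def}

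\subsection{Vanishing of the Obstructions}

Let $A$ be an AC $G_2$-instanton, and let $\psi=*\varphi$. Its deformations are governed by the operator
\[D_A(\xi,a)=\big(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\big).\]
Driscoll \cite[Section 4]{Dr} proves the following for non-critical rates $\mu\in(-5,0)$. The obstruction space $\mathcal O(A,\mu)$ is isomorphic to the kernel of $D_A$ on the Sobolev space of weight $-5-\mu$. If it vanishes, then the moduli space $\mathcal M(\Acan,\mu)$ is smooth near $A$, and its dimension is the virtual dimension. By elliptic regularity, elements of this kernel are smooth, have norm at most $Cr^{-5-\mu}$ in the AC metric, and satisfy the corresponding bounds on all derivatives.

\begin{theorem}\label{thm:unob}
Let $A$ be the standard $G_2$-instanton on $\R^7$, or any of the instantons on $\R^7$ in Theorem~\ref{thm:main}, or one of Oliveira's instantons \eqref{eq:oliv}. Then $\mathcal O(A,\mu)=0$ for every non-critical $\mu\in(-2,0)$.
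\end{theorem}

\begin{proof}
On $\R^7$ we may assume that $A$ is centred at the origin. Let $(\xi,a)$ lie in the kernel just described. Applying $d_A^*$ to the second component of $D_A(\xi,a)=0$ gives $d_A^*d_A\xi=0$. So $|\xi|^2$ is subharmonic and decays, which gives $\xi=0$. Thus $a$ solves the linearised instanton equation and $d_A^*a=0$. In the cylindrical metric, $a=O(e^{\nu t})$ with $\nu=-4-\mu<-2$.

On $M\setminus Z$ put
\[\zeta=-\int_t^\infty a(\partial_t),\qquad \alpha=a-d_A\zeta .\]
Then $\alpha$ is a solution of the linearised equation with no $dt$ component. Both $\zeta$ and $\alpha$ are $O(e^{\nu t})$. As in (Z1), both stay bounded in $C^\infty(\Sigma)$ near $Z$. We claim that $\alpha=0$.

On $\R^7$, apply Proposition~\ref{prop:mono} to $B=A+\epsilon\alpha$. Here $\cD(A)=0$ and $\cD(B)$ is of order $\epsilon^4$. The coefficients of $\epsilon^2$ give
\[\frac{d}{dt}\Big(e^{6t}\big(3\|\alpha\|^2-(\alpha,d_A\alpha\hk P)\big)\Big)\geq e^{6t}\|\dot\alpha+3\alpha\|^2 .\]
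We have $\dot\alpha-\cL\alpha=O(e^{(\nu-2)t})$ and $\nu<-2$. So Lemma~\ref{lem:ode} gives $\alpha=e^{-3t}z+O(e^{-7t/2})$ with $\cL z=-3z$. The quantity being differentiated therefore tends to zero at both ends. Hence $\dot\alpha=-3\alpha$, and boundedness near the origin gives $\alpha=0$.

On $\Lambda^2_-(N)$ we use the linear form of Proposition~\ref{prop:BSmono}. The monotone quantity is $O(e^{(4+2\nu)t})$, so it tends to zero at infinity. It also tends to zero as $t\to0$. Hence the vertical part of $\alpha$ is $e^{-2t}$ times a fixed form, and the horizontal part is constant. Since $\nu<-2$, both vanish.

In either case $a=d_A\zeta$. By (Z2), $\zeta$ is smooth on $M$. It decays and satisfies $d_A^*d_A\zeta=0$, so the maximum principle gives $\zeta=0$. Hence $a=0$.
\end{proof}

\subsection{The Moduli Spaces}

\begin{corollary}
Let $n=7$ or $8$, let $G=K$, and let $\lambda$ be the inclusion. The isomorphism classes of instantons on $\R^n$ that are AC with limit $\Acan$ and rate $\mu$ are parametrised by
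\[\begin{cases}\R^n\times\R_+&\text{if }-1\le\mu<0,\\ \R_+&\text{if }-2\le\mu<-1,\end{cases}\]
and there are none if $\mu<-2$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main}, each such instanton is standard, with some centre $p$ and some scale $c>0$. The norm of its curvature is a non-zero decaying function of $|x-p|$, and its value at $p$ is a non-zero multiple of $1/c$. So the isomorphism class determines $p$ and $c$.

Every standard instanton has rate $-1$, by the proof of Proposition~\ref{prop:exp}, and those with $p=0$ have rate $-2$. Conversely, if $\mu<-1$ then no translation is needed in Proposition~\ref{prop:exp}, so $p=0$. If $\mu<-2$ then $w=0$, which was excluded in the proof of Theorem~\ref{thm:main}.
\end{proof}

On $\R^7$ the virtual dimensions found in \cite{Dr}, namely $1$ for $\mu\in(-2,-1)$ and $8$ for $\mu\in(-1,0)$, are thus the true dimensions at every point. The space $\mathcal M(\Acan,\mu)$ of \cite{Dr} is a quotient by decaying gauge transformations only, so it also records a framing at infinity. For $G=G_2$ the ambiguity is finite, since the automorphism group of $\Acan$ is $\mathbb Z_3$. For Oliveira's instantons, the framing accounts for the whole moduli space.

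\begin{corollary}
On Oliveira's framed bundle over $\Lambda^2_-(S^4)$ or $\Lambda^2_-(\CP^2)$, and for $\mu\in(-2,0)$, the moduli space $\mathcal M(\Acan,\mu)$ is the circle $\mathcal C$. All of its points are unobstructed.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:BS} and (Z2), a point of the moduli space determines, and is determined by, the element $u\in\mathcal C$ in its temporal gauge. Every $u$ occurs, because each rotation in $\exp(\R T)$ can be cut off to give a gauge transformation over all of $M$. The last statement is Theorem~\ref{thm:unob}.
\end{proof}

This explains the virtual dimension $1$ computed for these instantons in \cite{Dr}. It is realised by rotating the framing, and no instanton in the moduli space breaks the symmetry.

\begin{thebibliography}{99}

\bibitem{BS} R.~L. Bryant and S.~M. Salamon. On the construction of some complete metrics with exceptional holonomy. \emph{Duke Math. J.}, 58:829--850, 1989.

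\bibitem{CH} B.~Charbonneau and D.~Harland. Deformations of nearly K\"ahler instantons. \emph{Comm. Math. Phys.}, 348:959--990, 2016.

\bibitem{Cl} A.~Clarke. Instantons on the exceptional holonomy manifolds of Bryant and Salamon. \emph{J. Geom. Phys.}, 82:84--97, 2014.

\bibitem{DT} S.~K. Donaldson and R.~P. Thomas. Gauge theory in higher dimensions. In \emph{The Geometric Universe}. Oxford University Press, 1998.

\bibitem{Dr} J.~Driscoll. Deformations of asymptotically conical $G_2$-instantons. arXiv:1911.01991.

\bibitem{FN} D.~B. Fairlie and J.~Nuyts. Spherically symmetric solutions of gauge theories in eight dimensions. \emph{J. Phys. A}, 17:2867--2872, 1984.

\bibitem{FuN} S.~Fubini and H.~Nicolai. The octonionic instanton. \emph{Phys. Lett. B}, 155:369--372, 1985.

\bibitem{Gh} T.~Ghosh. Deformation theory of asymptotically conical $\Spin(7)$-instantons. arXiv:2305.03646.

\bibitem{GN} M.~G\"unaydin and H.~Nicolai. Seven-dimensional octonionic Yang--Mills instanton and its extension to an heterotic string soliton. \emph{Phys. Lett. B}, 351:169--172, 1995.

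\bibitem{HILP} D.~Harland, T.~A. Ivanova, O.~Lechtenfeld and A.~D. Popov. Yang--Mills flows on nearly K\"ahler manifolds and $G_2$-instantons. \emph{Comm. Math. Phys.}, 300:185--204, 2010.

\bibitem{HN} D.~Harland and C.~N\"olle. Instantons and Killing spinors. \emph{J. High Energy Phys.}, 2012(3):082, 2012.

\bibitem{INSZ} R.~Ignat, L.~Nguyen, V.~Slastikov and A.~Zarnescu. Uniqueness of degree-one Ginzburg--Landau vortex in the unit ball in dimensions $N\geq7$. arXiv:1806.10453.

\bibitem{JK} W.~J\"ager and H.~Kaul. Rotationally symmetric harmonic maps from a ball into a sphere and the regularity problem for weak solutions of elliptic systems. \emph{J. Reine Angew. Math.}, 343:146--161, 1983.

\bibitem{LM} J.~D. Lotay and T.~B. Madsen. Instantons on flat space: explicit constructions. arXiv:2204.11517.

\bibitem{LO} J.~D. Lotay and G.~Oliveira. $\SU(2)^2$-invariant $G_2$-instantons. \emph{Math. Ann.}, 371:961--1011, 2018.

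\bibitem{Na} H.~Nakajima. Compactness of the moduli space of Yang--Mills connections in higher dimensions. \emph{J. Math. Soc. Japan}, 40:383--392, 1988.

\bibitem{Ol} G.~Oliveira. Monopoles on the Bryant--Salamon $G_2$-manifolds. \emph{J. Geom. Phys.}, 86:599--632, 2014.

\bibitem{Si} L.~Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.}, 118:525--571, 1983.

\bibitem{ST} J.~Stein and M.~Turner. $G_2$-instantons on the spinor bundle of the 3-sphere. arXiv:2303.07967.

\bibitem{Uh} K.~Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.}, 83:31--42, 1982.

\bibitem{Wa} H.-C. Wang. On invariant connections over a principal fibre bundle. \emph{Nagoya Math. J.}, 13:1--19, 1958.

\bibitem{Ya} B.~Yang. The uniqueness of tangent cones for Yang--Mills connections with isolated singularities. arXiv:math/0203077.

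\end{thebibliography}

\end{document}
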